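\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Hbf}{\mathbf{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\brak}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}
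\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{system}{System}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The Batchelor spectrum mode by mode\\ in stochastic fluid mechanics at fixed Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
According to Batchelor's 1959 prediction, each Fourier coefficient of a stationary passive scalar in a smooth flow has mean square of order $|k|^{-d}$, up to the diffusive wavenumber $\kappa^{-1/2}$. Bedrossian, Blumenthal and Punshon-Smith proved this law after summation over balls, for scalars advected by the stochastic 2D Navier--Stokes or 3D hyperviscous Navier--Stokes equations.

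For the same equations and the same forcing we prove the law for every individual mode, and we find its exact asymptotic form:
\[
\E|\hat g^\kappa(k)|^2=\chi\,|k|^{-d}\big[F(\sqrt\kappa|k|,k/|k|)+O(|k|^{-\delta})\big],
\]
uniformly in $k\neq0$ and in small $\kappa\ge0$. Here $\chi$ is the injection rate. The profile $F$ is continuous and strictly positive, and is given by a formula in terms of the linearized Lagrangian flow. The integral of $F(0,\cdot)$ over the sphere is the reciprocal of a Lyapunov exponent, which identifies the Batchelor constant. We also obtain the sharp constant in all moments of the cumulative spectrum, and show by example that the dependence on $k/|k|$ cannot be removed.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

A dye injected at large scales into a smooth incompressible flow is drawn into thinner and thinner filaments until molecular diffusion erases them. On $\T^d=(\R/2\pi\Z)^d$, $d=2$ or $3$, the usual model is
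\begin{equation}\label{eq:scalar}
\partial_t g_t^\kappa+u_t\cdot\grad g_t^\kappa-\kappa\Delta g_t^\kappa=b\,\dot\beta_t .
\end{equation}
Here $u_t$ is a statistically stationary, divergence-free velocity field, $b\not\equiv 0$ is a smooth real function of mean zero, and $\beta_t$ is a Brownian motion independent of $(u_t)$. The source supplies $L^2$ mass at the rate $\chi=\norm{b}_{L^2}^2$. Let $g^\kappa$ denote the stationary solution at time zero. Its \emph{power spectrum} is
\[
\Gamma_\kappa(k)=\E|\hat g^\kappa(k)|^2,\qquad \hat f(k)=(2\pi)^{-d/2}\int_{\T^d}f(x)e^{-ik\cdot x}\,\dee x,\qquad k\in\Z^d_0:=\Z^d\setminus\{0\}.
\]
In this setting, \emph{Batchelor's law} \cite{Batchelor} is the prediction
\begin{equation}\label{eq:prediction}
\Gamma_\kappa(k)\approx|k|^{-d}\qquad\text{for }1\ll|k|\lesssim\kappa^{-1/2}.
\end{equation}

The first rigorous result for a fluid equation is due to Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}. They took $u_t$ to solve the stochastic Navier--Stokes equations at a fixed Reynolds number. Using their work on Lagrangian chaos and mixing \cite{BBPSchaos,BBPSmix,BBPSunif}, they proved the \emph{cumulative} law
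\begin{equation}\label{eq:cumulative}
\big(\E\norm{\Pi_{\le N}g^\kappa}_{L^2}^{2p}\big)^{1/p}\approx_p\log N\qquad\text{for }N_0\le N\le\kappa^{-1/2},\quad 1\le p<\infty,
\end{equation}
for all small $\kappa\geq 0$, where $\Pi_{\le N}$ projects onto the modes $|k|\le N$. In \cite[Section 1.4]{BBPS} they posed three successively stronger statements as open problems: the law on dyadic shells, the pointwise law \eqref{eq:prediction}, and an asymptotic formula
\begin{equation}\label{eq:question}
\Gamma_\kappa(k)=C_B|k|^{-d}+o(|k|^{-d}).
\end{equation}

The closest later result is that of Cooperman and Rowan \cite{CRmass}. They obtained two-sided bounds of the predicted order on annuli of large fixed width, outside a set of radii of small logarithmic density. For bounded velocity fields with finitely many modes, their lower bound needs no exceptional set. Cumulative laws for deterministic sources and certain shear flows were proved by Liss and Mattingly \cite{LM} and by Blumenthal and Cooperman \cite{BC}. The examples of Blumenthal and Huynh \cite{BH} and of \cite{BC} show that a cumulative law is compatible with a very uneven distribution of mass in angle. Liss and Mattingly note that \eqref{eq:prediction} itself had not been proved in any setting.

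In this paper we settle the three problems, for the Navier--Stokes models of \cite{BBPS} and with no additional hypothesis. The shell law and the pointwise law are true. Formula \eqref{eq:question} is true for $1\ll|k|\ll\kappa^{-1/2}$ if $C_B$ is allowed to depend on $k/|k|$, and it is false in general if $C_B$ must be a constant.

\subsection{Batchelor's argument along Lagrangian trajectories}\label{sec:heuristic}

We first recall the heuristic that predicts the answer. A wave packet of scalar with position $x_t$ and large wavevector $\xi_t$ moves according to
\begin{equation}\label{eq:cotangent}
\dot x_t=u_t(x_t),\qquad\dot\xi_t=-Du_t(x_t)^\top\xi_t ,
\end{equation}
and loses mass at the rate $2\kappa|\xi_t|^2$. If $\log|\xi_t|$ grows at a mean speed $\lambda$, then a flux $\chi$ maintains a mass $\chi/\lambda$ per unit of $\log|k|$. This mass is spread over directions according to the stationary law of $\theta_t=\xi_t/|\xi_t|$. A packet that arrives at the wavenumber $|k|$ at time zero has kept the fraction $\exp(-2\kappa|k|^2I)$ of its mass, where
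\begin{equation}\label{eq:I}
I=\int_{-\infty}^0\frac{|\xi_t|^2}{|\xi_0|^2}\,\dee t .
\end{equation}
For a steady strain, $I=1/(2\lambda)$ and one recovers Batchelor's Gaussian cutoff. This picture is well known in physics. See Kraichnan \cite{Kraichnan} for fluctuating strain, Chertkov, Falkovich, Kolokolov and Lebedev \cite{CFKL} for the role of the Lyapunov exponent, and Antonsen, Fan, Ott and Garcia-Lopez \cite{AFOG} for the description by \eqref{eq:cotangent}.

\subsection{From wave packets to single modes}\label{sec:outline}

There are two obstacles to a proof. First, the wave packet description of a frequency $N$ is accurate only for a time $\ep\log N$, with $\ep$ small, and it fails at the low frequencies where the mass is injected. We deal with this by measuring the flux through a window of high frequencies. A renewal theorem shows that the expected time spent by $\xi_t$ in a given region is almost independent of the starting point, provided that the latter has much lower frequency. Thus it does not matter in what state the mass leaves the low frequencies. This gives the asymptotics of smooth averages of $\Gamma_\kappa$, with a power saving.

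Second, such averages involve a positive power of $N$ modes and say nothing about any one of them. We therefore prove separately that $|k|^d\Gamma_\kappa(k)$ is H\"older continuous at the scale $|k|$, up to a logarithm. The main estimate is a bound on the Fourier transform of the law of the separation of two particles, uniform in their initial distance and in $\kappa$. Its decay exponent exceeds $d$, which is what a Schur test needs to produce the factor $|k|^{-d}$. The power saving in the first step absorbs the logarithm.

Several tools come from earlier work. The twisted semigroups of Section \ref{sec:cotangent} are central to \cite{BBPSmix}. Bedrossian, Flynn and Punshon-Smith \cite{BFPS} combined them with Egorov's theorem to prove mixing in negative Sobolev spaces. Our renewal argument is an instance of the spectral method for Markov chains \cite{HH}, with an exponential error term as in \cite{Stone}. The use of the noise in a short final time interval to regularize a law appears, for Navier--Stokes, in \cite{DR}.

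\subsection{Main results}\label{sec:results}

The velocity field solves one of the following systems, with fixed $\nu>0$ and $\nu'\ge0$.

\begin{system}[2D Navier--Stokes]\label{sys:2D}
On $\T^2$,
\[
\partial_tu_t+u_t\cdot\grad u_t=-\grad p_t+\nu\Delta u_t+Q\dot W_t,\qquad\Div u_t=0 .
\]
\end{system}

\begin{system}[3D hyperviscous Navier--Stokes]\label{sys:3D}
On $\T^3$,
\[
\partial_tu_t+u_t\cdot\grad u_t=-\grad p_t+\nu'\Delta u_t-\nu\Delta^2u_t+Q\dot W_t,\qquad\Div u_t=0 .
\]
\end{system}

As in \cite{BBPS}, the mode $k$ is forced with amplitude comparable to $|k|^{-\alpha}$ for some $\alpha>5d/2$; see Assumption \ref{ass:noise}. We allow $\kappa=0$, in which case $g^0$ is the vanishing diffusivity limit of $g^\kappa$; see Section \ref{sec:inputs}. Implicit constants may depend on the fluid and on $b$, but never on $\kappa$, $k$, $N$ or $t$.

\subsubsection{The pointwise Batchelor spectrum}

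The quantities in Section \ref{sec:heuristic} are defined by the next proposition. Most of it is close to results of \cite{BBPSchaos,BBPSmix}; it is proved in Section \ref{sec:twisted}.

\begin{proposition}\label{prop:stationary}
The process $(u_t,x_t,\theta_t)$ has a unique stationary probability measure $\hat\mu$. There is a constant $\lambda>0$ such that $n^{-1}\log|\xi_n|\to\lambda$ almost surely, for all initial data. It is minus the smallest Lyapunov exponent of the Lagrangian flow, and equals the largest one if $d=2$. For the two-sided stationary process, the integral $I$ in \eqref{eq:I} is almost surely finite.
\end{proposition}

From now on $(\theta_0,I)$ refers to this stationary process, and $\dee\theta$ is surface measure on $\Sp^{d-1}$.

\begin{theorem}[Batchelor's law, mode by mode]\label{thm:main}
There are $\kappa_0,\delta>0$ and a continuous, strictly positive function $F$ on $[0,\infty)\times\Sp^{d-1}$, all independent of $b$, such that for all $\kappa\in[0,\kappa_0]$ and all $k\in\Z_0^d$,
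\begin{equation}\label{eq:main}
\Big|\,|k|^d\,\E|\hat g^\kappa(k)|^2-\chi F\Big(\sqrt\kappa|k|,\frac{k}{|k|}\Big)\Big|\lesssim|k|^{-\delta}.
\end{equation}
The function $F$ is determined by
\begin{equation}\label{eq:F}
\int_{\Sp^{d-1}}\varphi(\theta)F(K,\theta)\,\dee\theta=\frac1\lambda\,\E\big[\varphi(\theta_0)e^{-2K^2I}\big],\qquad\varphi\in C(\Sp^{d-1}),
\end{equation}
and it satisfies
\begin{equation}\label{eq:Fbounds}
\norm{F(K,\cdot)}_{C^\delta}\lesssim(1+K)^{-\delta},\qquad0\le F(0,\theta)-F(K,\theta)\lesssim K^\delta .
\end{equation}
\end{theorem}

In particular, \eqref{eq:question} holds for $1\ll|k|\ll\kappa^{-1/2}$ with $C_B=\chi F(0,k/|k|)$. The two-sided law extends down to the lowest mode and up to any multiple of the diffusive wavenumber.

\begin{corollary}\label{cor:twosided}
For each $L\ge1$ and all sufficiently small $\kappa\ge0$,
\[
\E|\hat g^\kappa(k)|^2\approx_L|k|^{-d}\qquad\text{for every }k\in\Z^d\text{ with }0<|k|\le L\kappa^{-1/2}.
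\]
\end{corollary}

\begin{remark}
The error in \eqref{eq:main} is additive. When $\sqrt\kappa|k|\to\infty$ it may exceed the main term, and \eqref{eq:main} is then only an upper bound.
\end{remark}

\subsubsection{Shells, balls and higher moments}

Summing over directions leaves only the constant $\chi/\lambda$.

\begin{corollary}\label{cor:shells}
Let $\kappa\in[0,\kappa_0]$.
\begin{enumerate}[label=(\alph*)]
\item For all $1\le h\le N$,
\[
\sum_{N\le|k|<N+h}\Gamma_\kappa(k)=\frac\chi\lambda\log\Big(1+\frac hN\Big)\Big[1+O\big(h^{-1}+N^{-\delta}+(\sqrt\kappa N)^\delta\big)\Big].
\]
\item For all $N\ge1$, $\ \E\norm{\Pi_{\le N}g^\kappa}_{L^2}^2=\frac\chi\lambda\log\min\{N,\kappa^{-1/2}\}+O(1)$.
\item For $0<s<1$, with $\norm{g}_{H^s}^2=\sum|k|^{2s}|\hat g(k)|^2$,
\[
\lim_{\kappa\to0}\kappa^s\,\E\norm{g^\kappa}_{H^s}^2=\frac\chi\lambda\int_0^\infty K^{2s-1}\,\E e^{-2K^2I}\,\dee K\in(0,\infty).
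\]
\end{enumerate}
\end{corollary}

Part (a) covers dyadic shells and annuli of large fixed width, with no exceptional radii. Part (c) may be compared with the bound $\kappa^{-s}|\log\kappa|$ of \cite{BBPS}. The next result shows that the constant in \eqref{eq:cumulative} is asymptotically $\chi/\lambda$ for every $p$.

\begin{theorem}[Law of large numbers for the cumulative spectrum]\label{thm:LLN}
For every $p\in[1,\infty)$,
\[
\lim_{N\to\infty}\ \sup_{0\le\kappa\le N^{-2}}\E\,\Big|\frac{\norm{\Pi_{\le N}g^\kappa}_{L^2}^2}{\log N}-\frac\chi\lambda\Big|^p=0 .
\]
\end{theorem}

\subsubsection{Anisotropy at small scales}

The next result is a Navier--Stokes counterpart of the angular concentration found in \cite{BH,BC}.

\begin{theorem}\label{thm:aniso}
In System \ref{sys:2D}, force the mode proportional to $(\sin x^2,0)$ with amplitude $1$, and every other mode with amplitude $\ep|k|^{-\alpha}$. As $\ep\to0$, the probability measure $\lambda F(0,\theta)\,\dee\theta$ concentrates on $\{(0,\pm1)\}$. Hence, for small $\ep>0$, the function $F(0,\cdot)$ is not constant and \eqref{eq:question} fails for every constant $C_B$.
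\end{theorem}

\subsection{Open problems}

\begin{itemize}[leftmargin=*]
\item \textbf{Higher moments of one mode.} Theorem \ref{thm:main} concerns second moments. We do not determine the size of $\E|\hat g^\kappa(k)|^{2p}$ for $p>1$, where intermittency may appear.
\item \textbf{Degenerate forcing.} Mixing at $\kappa=0$ is known for System \ref{sys:2D} with finitely many forced modes \cite{CRmix}. Section \ref{sec:regularity} uses only the noise in the modes $|k|_\infty=1$, but Section \ref{sec:cotangent} uses the noise in all modes.
\item \textbf{The error term.} Our exponent $\delta$ comes from a compactness argument and is not explicit.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Fluid models}

Let $\{e_m\}$, $m=(k,i)\in\Z_0^d\times\{1,\dots,d-1\}$, be the real Fourier basis of mean-zero, divergence-free $L^2$ fields. Each $e_m$ is a constant vector orthogonal to $k$ multiplied by $\sin(k\cdot x)$ or $\cos(k\cdot x)$. The noise is $QW_t=\sum_mq_me_mW_t^m$, with independent Brownian motions $W^m$.

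\begin{assumption}\label{ass:noise}
For some $\alpha>5d/2$ we have $q_m\approx|k|^{-\alpha}$ for all $m=(k,i)$.
\end{assumption}

This allows us to fix exponents with
\begin{equation}\label{eq:sigma}
\max\{2d,\alpha-2(d-1)\}<\sigma<\alpha-\tfrac d2,\qquad\max\{\sigma,\tfrac{3d}2+2,\alpha-2d+3\}<\sigma'<\sigma+1 .
\end{equation}
Let $\Hbf$ and $\Hbf'$ be the spaces of mean-zero, divergence-free fields in $H^\sigma$ and $H^{\sigma'}$. Then $\Hbf$ is an admissible state space in \cite{BBPS}, $\Hbf\subset C^3$, and $\Hbf'\subset C^{d+2,\gamma_0}$ for some $\gamma_0\in(0,1)$. A \emph{smooth field} will mean a $C^\infty$ element of $\Hbf$.

Let $A$ be the dissipation operator and $B(v,w)$ the Leray projection of $v\cdot\grad w$. Both systems have the mild form
\begin{equation}\label{eq:mild}
u_t=e^{-tA}u_0+Z_t-\cB(u,u)_t,
\end{equation}
where
\[
Z_t=\int_0^te^{-(t-s)A}Q\,\dee W_s,\qquad\cB(v,w)_t=\int_0^te^{-(t-s)A}B(v_s,w_s)\,\dee s .
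\]
This equation is globally well posed in $\Hbf$, its solution depends continuously on $(u_0,Z)$, and it has a unique stationary measure $\mu$; see \cite[Section 2.1]{BBPS} and \cite{KS}. We write $\E_u$ for expectation with $u_0=u$. Without a subscript, the velocity is stationary.

Since $\sigma'<\alpha+1-d/2$, the process $Z$ is a Gaussian element of $C([0,1];\Hbf')$. For $s>d/2$ the map $B:H^s\times H^s\to H^{s-1}$ is bounded, and $\|e^{-tA}\|_{H^s\to H^{s+r}}\lesssim t^{-r/(2d-2)}$ for $t\le1$, $r\ge0$. As $\sigma'<\sigma+1$, \eqref{eq:mild} gives
\begin{equation}\label{eq:smoothing}
\sup_{1/2\le t\le1}\norm{u_t}_{\Hbf'}\lesssim1+\sup_{t\le1}\norm{u_t}_\Hbf^2+\sup_{t\le1}\norm{Z_t}_{\Hbf'} .
\end{equation}
For the same reason $u_0\mapsto u_{1/2}$ is pathwise continuous from $\Hbf$ to $\Hbf'$, and $t\mapsto u_t$ is continuous in $\Hbf'$ if $u_0\in\Hbf'$.

\subsection{Lyapunov functions, Lagrangian chaos and uniform mixing}\label{sec:inputs}

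We use three results of Bedrossian, Blumenthal and Punshon-Smith, all of which are restated in \cite{BBPS}. Let $\norm{u}_{\mathbf W}$ be $\norm{\operatorname{curl}u}_{L^2}$ if $d=2$ and $\norm{u}_{L^2}$ if $d=3$. For a fixed small $\eta>0$, put
\[
V_j(u)=(1+\norm{u}_\Hbf^2)^j\exp(\eta\norm{u}_{\mathbf W}^2),\qquad V=V_1 .
\]

\begin{lemma}[{\cite[Lemma 3.7]{BBPSmix}}]\label{lem:moments}
There is $\ep_0>0$ with the following property. For all $j,C_0\ge0$ there is $C$ such that, for all $u\in\Hbf$ and $T>0$,
\begin{align}
\E_u\Big[e^{C_0\int_0^T\norm{\grad u_t}_{L^\infty}\dee t}\sup_{t\le T}V_j(u_t)\Big]&\le Ce^{CT}V_j(u),\label{eq:V1}\\
\E_u\Big[e^{C_0\int_0^1\norm{\grad u_t}_{L^\infty}\dee t}\,V_j(u_1)^{1+\ep_0}\Big]&\le CV_j(u).\label{eq:V2}
\end{align}
\end{lemma}

By \eqref{eq:V2}, $\E_uV_j(u_1)\le\frac12V_j(u)+C$. Hence $\int V_j\,\dee\mu<\infty$ and $\sup_n\E_uV_j(u_n)\lesssim V_j(u)$. We write $\bar V$ for some $V_j$, where $j$ may increase from line to line. By \eqref{eq:V1}, the quantity
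\begin{equation}\label{eq:D}
\cD_T=(1+T)\,e^{\int_0^T\norm{\grad u_t}_{L^\infty}\dee t}\Big(1+\sup_{t\le T}\norm{u_t}_\Hbf\Big)
\quad\text{satisfies}\quad\E_u\cD_T^n\lesssim_ne^{C_nT}\bar V(u).
\end{equation}

\begin{theorem}[Lagrangian chaos, \cite{BBPSchaos}]\label{thm:chaos}
Let $\phi^t$ be the flow of $(u_t)$. There is $\lambda_1>0$ such that $t^{-1}\log|D\phi^t(x)|\to\lambda_1$ almost surely, for every $x$ and every $u_0$ in the support of $\mu$.
\end{theorem}

Let $S^\kappa_{t,s}$ be the solution operator of \eqref{eq:scalar} without its source, and put $f_t=S^\kappa_{t,0}b$. We use throughout that $\norm{f_t}_{L^2}^2\le\chi$. The next statement is the uniform mixing theorem of \cite{BBPSunif}, integrated against $\mu$.

\begin{theorem}[Uniform mixing, \cite{BBPSunif}]\label{thm:mixing}
There are $\kappa_0\in(0,1]$ and $c>0$ such that $\E\norm{f_t}_{H^{-1}}^2\lesssim e^{-ct}$ for all $t\ge0$ and $\kappa\in[0,\kappa_0]$.
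\end{theorem}

With a two-sided stationary velocity, the integral $g^\kappa=\int_{-\infty}^0S^\kappa_{0,s}b\,\dee\beta_s$ therefore converges in $L^2(\Omega;H^{-1})$. For $\kappa>0$, the law of $(u_0,g^\kappa)$ is the unique stationary measure of \cite{BBPS}, and $2\kappa\E\norm{\grad g^\kappa}_{L^2}^2=\chi$. Since $S^\kappa_{t,0}b\to S^0_{t,0}b$ in $L^2$ as $\kappa\to0$, dominated convergence shows that $g^\kappa\to g^0$ in $L^2(\Omega;H^{-1})$. By It\^o's isometry and stationarity,
\begin{equation}\label{eq:Gamma}
\Gamma_\kappa(k)=\int_0^\infty\E|\hat f_t(k)|^2\,\dee t .
\end{equation}

\subsection{Dependence on the noise}

For $\tau\le1$, let $\cX_\tau$ be $C([0,\tau];\Hbf')$ or $C([0,\tau];\Hbf)$. The first is meant unless we say otherwise. On either space, $\cB$ has norm $O(\tau^{1/2})$.

\begin{lemma}\label{lem:fixed}
If $R\tau^{1/2}$ is small and $\norm{v}_{\cX_\tau}<R$, the equation $u=v-\cB(u,u)$ has a unique solution $u=\mathcal U(v)$ of norm at most $2R$. The map $\mathcal U$ is smooth, $\norm{D\mathcal U-\Id}\lesssim R\tau^{1/2}$, and $\|D^j\mathcal U\|\lesssim_j1$ for $j\ge1$.
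\end{lemma}

\begin{proof}
Apply the contraction principle and the implicit function theorem, and differentiate the equation.
\end{proof}

\begin{lemma}\label{lem:split}
Let $h_1,\dots,h_n$ be linearly independent smooth fields, and let $\Sigma$ be the Gram matrix of the $Q^{-1}h_j$ in $L^2$. On $[0,\tau]$,
\[
Z_t=\bar Z_t+\sum_j\zeta_jH_t^j,\qquad H_t^j=\frac1\tau\int_0^te^{-(t-s)A}h_j\,\dee s=\frac t\tau h_j+O(\tau)\ \text{ in }\Hbf',
\]
where $\zeta\sim N(0,\tau\Sigma^{-1})$ and $\bar Z$ is a centered Gaussian process independent of $\zeta$.
\end{lemma}

\begin{proof}
Define $\zeta$ by $(\Sigma\zeta)_j=\brak{W_\tau,Q^{-1}h_j}$. Then $W_t-\frac t\tau\sum_j\zeta_jQ^{-1}h_j$ is uncorrelated with $\zeta$.
\end{proof}

\begin{lemma}\label{lem:support}
For every $u\in\Hbf$, the support of the law of $(u_t)_{t\le1}$ under $\PP_u$ is $\{v\in C([0,1];\Hbf):v_0=u\}$.
\end{lemma}

\begin{proof}
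Such a path $v$ solves \eqref{eq:mild} with $Z_t$ replaced by $v_t-e^{-tA}u+\cB(v,v)_t$, a continuous path in $\Hbf$ that starts at $0$. The Cameron--Martin space of $Z$ contains all smooth paths from $0$ with finitely many modes, and these are dense. The claim follows by continuous dependence on $Z$.
\end{proof}

\section{Regularity of the spectrum in the wavenumber}\label{sec:regularity}

This section proves the following estimate, which compares a single mode with its neighbors.

\begin{proposition}\label{prop:holder}
There is $\gamma\in(0,\frac12]$ such that, for $\kappa\in[0,\kappa_0]$ and $k,k'\in\Z_0^d$ with $|k-k'|\le|k|/2$,
\[
|k|^d\,\Gamma_\kappa(k)\lesssim\frac{\log(2|k|)}{(1+\sqrt\kappa|k|)^\gamma},\qquad
|k|^d\,|\Gamma_\kappa(k)-\Gamma_\kappa(k')|\lesssim\Big(\frac{|k-k'|}{|k|}\Big)^\gamma\frac{\log(2|k|)}{(1+\sqrt\kappa|k|)^\gamma}.
\]
\end{proposition}

Let $\widetilde W,\widetilde W'$ be Brownian motions in $\R^d$, independent of each other and of the fluid. Define
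\[
X_t=x+\int_0^tu_s(X_s)\,\dee s+\sqrt{2\kappa}\,\widetilde W_t,\qquad Y_t=y+\int_0^tu_s(Y_s)\,\dee s+\sqrt{2\kappa}\,\widetilde W'_t .
\]
Given the velocity, the equation for $f_t$ is the forward Kolmogorov equation of $X_t$. The Markov property of $(u_t)$ therefore gives
\begin{equation}\label{eq:twopoint}
\E|\hat f_{t+1}(k)|^2=(2\pi)^{-d}\,\E\iint\cK_k(u_t;x,y)f_t(x)f_t(y)\,\dee x\,\dee y,\qquad\cK_k(u;x,y)=\E_ue^{-ik\cdot(X_1-Y_1)}.
\end{equation}
We shall bound $\cK_k$ in terms of $d_\kappa(x,y)=\dist(x,y)+\sqrt\kappa$.

\subsection{Oscillation over a short time}

\begin{lemma}\label{lem:osc}
Let $\zeta$ be a centered Gaussian variable with variance $\approx\tau\le1$. Let $\Theta:\R\to\R$ be measurable, with $\Theta'\gtrsim\tau$ on $[-1,1]$ and $\norm{\Theta'}_{C^{d,\gamma_0}[-1,1]}\lesssim1$. Then for $\Lambda>0$,
\[
|\E e^{-i\Lambda\Theta(\zeta)}|\lesssim\tau^{-C}\Lambda^{-d-\gamma_0}+e^{-c/\tau}.
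\]
\end{lemma}

\begin{proof}
Multiply the Gaussian density by a cutoff in $C_c^\infty(-1,1)$ that equals $1$ on $[-\frac12,\frac12]$, and call the product $\varrho$. This changes the expectation by $O(e^{-c/\tau})$. What remains is the Fourier transform at $\Lambda$ of $(\varrho/\Theta')\circ\Theta^{-1}$. This function is supported in an interval of bounded length and has $C^{d,\gamma_0}(\R)$ norm $O(\tau^{-C})$.
\end{proof}

\begin{lemma}\label{lem:short}
If $\tau$ is small and $\norm{u}_{\Hbf'}\le\tau^{-1/4}$, then for all $x,y\in\T^d$, $k\in\Z_0^d$ and $\kappa\in[0,1]$,
\[
|\E_ue^{-ik\cdot(X_\tau-Y_\tau)}|\lesssim\tau^{-C}\big(|k|\,d_\kappa(x,y)\big)^{-d-\gamma_0}+e^{-c/\sqrt\tau}.
\]
\end{lemma}

\begin{proof}
Choose lifts of $x,y$ to $\R^d$ with $r:=|x-y|=\dist(x,y)$, and put $\hat k=k/|k|$. We may assume that $d_\kappa(x,y)>0$.

We begin with an ODE estimate. Suppose that $U_t(\zeta,\cdot)$, $t\le\tau$, are vector fields of norm $O(\tau^{-1/4})$ in $C^{d+2,\gamma_0}([-1,1]\times\T^d)$, and that $p_t,n_t\in\R^d$ are continuous with $|n_t|\lesssim1$. Let
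\begin{equation}\label{eq:family}
\mathsf X_t(\zeta,l)=p_t+l\,n_t+\int_0^tU_s(\zeta,\mathsf X_s(\zeta,l))\,\dee s .
\end{equation}
Rescale time to $[0,1]$. Then $\mathsf X_t-p_t-ln_t$ starts at $0$ and solves an ODE whose right side has $C^{d+2,\gamma_0}$ norm $O(\tau^{3/4})$, jointly in the unknown and in $(\zeta,l)$. Differentiation and Gr\"onwall's inequality give
\begin{equation}\label{eq:ODE}
\norm{\mathsf X_t-p_t-l\,n_t}_{C^{d+2,\gamma_0}([-1,1]\times\R)}\lesssim\tau^{3/4}.
\end{equation}

\emph{Case 1: $r\ge\sqrt\kappa$.} Here we use the noise in the fluid. There are two non-parallel $j\in\Z^d$ with $|j|_\infty=1$ and $|e^{ij\cdot(x-y)}-1|\gtrsim r$. Indeed, the coordinate vector $j_1$ of the largest component of $x-y$ has this property. If $j_2$ is another coordinate vector, then by the triangle inequality so does $j_2$ or $j_1+j_2$. One of these two vectors $j$ makes an angle $\gtrsim1$ with the line $\R k$, so there is a unit vector $v\perp j$ with $v\cdot\hat k\gtrsim1$. For a suitable phase $\omega$, the smooth field $h(x')=v\cos(j\cdot x'+\omega)$ then satisfies
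\begin{equation}\label{eq:h}
\hat k\cdot(h(x)-h(y))\gtrsim r .
\end{equation}

Write $Z=\bar Z+\zeta H$ as in Lemma \ref{lem:split}. The variance of $\zeta$ is $\approx\tau$. Condition on $(\bar Z,\widetilde W,\widetilde W')$. Outside an event of probability $O(e^{-c/\sqrt\tau})$,
\[
\|\bar Z\|_{\cX_\tau}\le\tau^{-1/4},\qquad\sup_{t\le\tau}\big(|\widetilde W_t|+|\widetilde W_t'|\big)\le\tau^{1/4}.
\]
For $|\zeta|\le1$ the velocity is then $U(\zeta)=\mathcal U(e^{-tA}u+\bar Z+\zeta H)$. By Lemma \ref{lem:fixed}, in the norm of $\Hbf'$,
\[
U_t=O(\tau^{-1/4}),\qquad\partial_\zeta U_t=\frac t\tau h+O(\tau^{1/4}),\qquad\partial_\zeta^iU_t=O_i(1)\quad(i\ge1).
\]
In \eqref{eq:family} take
\[
p_t=y+\sqrt{2\kappa}\,\widetilde W_t',\qquad n_t=r^{-1}\big(x-y+\sqrt{2\kappa}(\widetilde W_t-\widetilde W_t')\big)=n_0+O(\tau^{1/4}).
\]
Then $\mathsf X_t(\zeta,0)=Y_t$ and $\mathsf X_t(\zeta,r)=X_t$. Hence $k\cdot(X_\tau-Y_\tau)=|k|r\,\Theta(\zeta)$, where
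\[
\Theta(\zeta)=\frac1r\int_0^r\hat k\cdot\partial_l\mathsf X_\tau(\zeta,l)\,\dee l .
\]
By \eqref{eq:ODE}, $\norm{\Theta'}_{C^{d,\gamma_0}}\lesssim1$. To bound $\Theta'$ from below, differentiate \eqref{eq:family}:
\[
\partial_\zeta\partial_l\mathsf X_\tau=\int_0^\tau\Big(DU_t\,\partial_\zeta\partial_l\mathsf X_t+D^2U_t(\partial_\zeta\mathsf X_t,\partial_l\mathsf X_t)+D\partial_\zeta U_t\,\partial_l\mathsf X_t\Big)\,\dee t .
\]
By \eqref{eq:ODE}, the first two terms contribute $O(\tau^{3/2})$. For $0\le l\le r$ we also have $\mathsf X_t=y+ln_0+O(\tau^{1/4})$ and $\partial_l\mathsf X_t=n_0+O(\tau^{1/4})$. So the third term contributes $\frac\tau2Dh(y+ln_0)n_0+O(\tau^{5/4})$. Averaging in $l$ and using \eqref{eq:h}, we get
\[
\Theta'(\zeta)=\frac\tau2\,\frac{\hat k\cdot(h(x)-h(y))}{r}+O(\tau^{5/4})\gtrsim\tau .
\]
Now apply Lemma \ref{lem:osc} with $\Lambda=|k|r\approx|k|d_\kappa(x,y)$.

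\emph{Case 2: $r<\sqrt\kappa$.} Here we use the molecular noise. Write $\widetilde W_t=\bar W_t+\frac t\tau\zeta\hat k$, where $\zeta=\hat k\cdot\widetilde W_\tau\sim N(0,\tau)$ is independent of $\bar W$. Condition on $(Z,\bar W,\widetilde W')$, which fixes the velocity and $Y_\tau$. Outside an event of probability $O(e^{-c/\sqrt\tau})$, the velocity has norm $O(\tau^{-1/4})$ in $\cX_\tau$. In \eqref{eq:family} take $U_t=u_t$, $p_t=x+\sqrt{2\kappa}\,\bar W_t$ and $n_t=\frac t\tau\hat k$. Then $X_\tau$ is the value of $\mathsf X_\tau$ at $l=\sqrt{2\kappa}\,\zeta$. By \eqref{eq:ODE}, the function $\Theta(\zeta)=\hat k\cdot X_\tau/\sqrt{2\kappa}$ satisfies $\norm{\Theta'-1}_{C^{d,\gamma_0}}\lesssim\tau^{3/4}$. Apply Lemma \ref{lem:osc} with $\Lambda=\sqrt{2\kappa}|k|\approx|k|d_\kappa(x,y)$.
\end{proof}

\subsection{The two-point kernel}

\begin{lemma}\label{lem:kernel}
There is $\gamma\in(0,\frac12]$ such that, for $|k-k'|\le|k|/2$,
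\[
|\cK_k(u;x,y)|\lesssim\frac{\bar V(u)}{(1+|k|d_\kappa(x,y))^{d+\gamma}},\qquad
|(\cK_k-\cK_{k'})(u;x,y)|\lesssim\Big(\frac{|k-k'|}{|k|}\Big)^\gamma\frac{\bar V(u)}{(1+|k|d_\kappa(x,y))^{d+\gamma}} .
\]
\end{lemma}

\begin{proof}
Gr\"onwall's inequality, applied forward and backward in time, gives
\begin{equation}\label{eq:distortion}
\cD^{-1}d_\kappa(x,y)\le d_\kappa(X_t,Y_t)\le\cD\,d_\kappa(x,y)\quad(t\le1),\qquad\cD=C\cD_1\Big(1+\sup_{t\le1}|\widetilde W_t-\widetilde W_t'|\Big).
\end{equation}
Let $\Lambda=|k|d_\kappa(x,y)$ be large, and put $\tau=\Lambda^{-\ep}$ with $\ep>0$ small. By \eqref{eq:smoothing}, \eqref{eq:D} and Chebyshev's inequality, we have $\norm{u_{1-\tau}}_{\Hbf'}\le\tau^{-1/4}$ and $\cD\le\tau^{-1}$ outside an event of probability $O(\bar V(u)\Lambda^{-d-1})$. The Markov property at time $1-\tau$ and Lemma \ref{lem:short} yield
\[
|\cK_k(u;x,y)|\lesssim\tau^{-C}(\tau\Lambda)^{-d-\gamma_0}+e^{-c/\sqrt\tau}+\bar V(u)\Lambda^{-d-1}.
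\]
For small $\ep$ this gives $|\cK_k|\lesssim\bar V(u)(1+\Lambda)^{-d-\gamma_0/2}$, a bound which is trivial for bounded $\Lambda$. It also holds for $\cK_{k'}$. On the other hand, by \eqref{eq:distortion},
\[
|\cK_k-\cK_{k'}|\le|k-k'|\,\E_u\dist(X_1,Y_1)\lesssim\bar V(u)\frac{|k-k'|}{|k|}\Lambda .
\]
Take the geometric mean of these bounds with weights $1-\gamma$ and $\gamma$, where $\gamma$ is small.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:holder}}]
Split the integral \eqref{eq:Gamma} at $t=1$ and $t=T:=C\log(2|k|)$. The $H^2$ energy estimate gives $\norm{f_t}_{H^2}\lesssim\cD_1^C$ for $t\le1$. So the first part is $O(|k|^{-4})=O(|k|^{-d-1})$. By Theorem \ref{thm:mixing}, the last part is also $O(|k|^{-d-1})$ if $C$ is large. The same holds for $k'$. These errors are admissible, because $\sqrt\kappa\le1$, $\gamma\le\frac12$, and $|k-k'|\ge1$ unless $k=k'$.

For $1\le t\le T$ use \eqref{eq:twopoint}, Lemma \ref{lem:kernel} and Schur's test, together with
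\[
\sup_x\int_{\T^d}(1+|k|d_\kappa(x,y))^{-d-\gamma}\,\dee y\lesssim|k|^{-d}(1+\sqrt\kappa|k|)^{-\gamma},\qquad\E\big[\bar V(u_t)\norm{f_t}_{L^2}^2\big]\le\chi\int\bar V\,\dee\mu .
\]
Integration in $t$ produces the logarithm.
\end{proof}

\section{Renewal theory for the cotangent process}\label{sec:cotangent}

Let $\cM=\T^d\times(\R^d\setminus\{0\})$. The \emph{cotangent process} is $w_t=(u_t,x_t,\xi_t)\in\Hbf\times\cM$, where $(x_t,\xi_t)$ solves \eqref{eq:cotangent}. We also write $w_t=(z_t,\rho_t)$, with $z_t=(u_t,x_t,\theta_t)$ and $\rho_t=\log|\xi_t|$. The dynamics commutes with translations of $\rho$. For $K\ge0$ define the damped semigroup
\[
P_t^K\Phi(w)=\E_w\Big[\Phi(w_t)\exp\Big(-2K^2\int_0^t|\xi_s|^2\,\dee s\Big)\Big].
\]

\subsection{Irreducibility and the strong Feller property}

For a smooth field $h$ put $\Xi_h(x,\xi)=(h(x),-Dh(x)^\top\xi)$. At each point of $\cM$, the map $h\mapsto\Xi_h(x,\xi)$ is onto $\R^{2d}$. Indeed, any vector is the image of $\xi$ under a traceless matrix. Moreover, an affine divergence-free field near $x$ extends to a smooth field, by cutting off its stream function or vector potential.

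The strong Feller property for the projective processes is proved in \cite{BBPSchaos}. We need it with the extra variable $\rho$, so we include a proof. It averages over a finite-dimensional family of Girsanov shifts, in the spirit of the superstructure method of \cite{DLS}.

\begin{lemma}\label{lem:feller}
The law of $w_1$ under $\PP_w$ has full support in $\Hbf\times\cM$, and it is continuous in $w$ for the total variation distance.
\end{lemma}

\begin{proof}
Join $(x,\xi)$ to a given point of $\cM$ by a smooth curve. By surjectivity and a partition of unity in time, the curve solves \eqref{eq:cotangent} for a continuous path of smooth fields. We can alter this path near $t=0$ and $t=1$ to give it prescribed endpoints in $\Hbf$, while moving $(x_1,\xi_1)$ arbitrarily little. Lemma \ref{lem:support} gives the first claim.

For the second, recall that $w_{1/2}\in\Hbf'\times\cM$ is pathwise continuous in $w\in\Hbf\times\cM$, and that Markov kernels do not increase total variation. So it suffices to fix $w=(u,x,\xi)\in\Hbf'\times\cM$ and $\ep>0$, and to find $\tau\le\frac12$ with
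\begin{equation}\label{eq:TVgoal}
\limsup_{w'\to w\text{ in }\Hbf'\times\cM}d_{TV}\big(\Law_{w'}(w_\tau),\Law_w(w_\tau)\big)\le2\ep .
\end{equation}
Constants below may depend on $w$. Choose smooth fields $h_1,\dots,h_{2d}$ such that the $\Xi_{h_j}(x,\xi)$ form the standard basis, and put $h_\zeta=\sum\zeta_jh_j$ for $|\zeta|\le1$. Let $u_t$ start from $u$. Let $T$ be the first time at which $\norm{u_t}_{\Hbf'}=\norm{u}_{\Hbf'}+1$, and let $\bar u_t=u_{t\wedge T}$. Take $\tau$ so small that $\PP(T\le\tau)\le\ep$, and set $\psi_t=\min\{1,2(1-t/\tau)\}$. For $w'=(u',x',\xi')$ within distance $\tau$ of $w$, solve
\[
\partial_tv+Av+B(\bar u,v)+B(v,\bar u)+\psi B(v,v)=h_\zeta,\qquad v_0=u'-u .
\]
For small $\tau$, the contraction principle gives an adapted solution in $\cX_\tau$. It is smooth in $(u',\zeta)$ and satisfies
\[
\norm{v}_{\cX_\tau}\lesssim\iota:=\norm{u'-u}_{\Hbf'}+|\zeta|,\qquad\partial_{\zeta_j}v_t=t\,h_j+O(\tau^{3/2}).
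\]
By \eqref{eq:sigma}, $\alpha<\sigma'-1+2(d-1)$. So Duhamel's formula also gives $\norm{v_t}_{H^\alpha}\le C_\tau\iota$ on $[\tau/2,\tau]$.

On $\{T>\tau\}$, the field $u_t+\psi_tv_t$ solves the fluid equation from $u'$ with the extra force $\dot\psi_tv_t+\psi_th_\zeta$, and it equals $u_\tau$ at time $\tau$. The image of this force under $Q^{-1}$ is adapted and bounded by $C_\tau\iota$ in $L^2$. Let $y(w',\zeta)\in\cM$ be the value at time $\tau$ of the solution of \eqref{eq:cotangent} from $(x',\xi')$ with velocity $\bar u+\psi v$. By Girsanov's theorem, for each deterministic $\zeta$,
\begin{equation}\label{eq:girsanov}
d_{TV}\big(\Law_{w'}(w_\tau),\Law(u_\tau,y(w',\zeta))\big)\le\ep+C_\tau\iota .
\end{equation}
Linearizing \eqref{eq:cotangent}, we find
\[
\partial_\zeta y(w',\zeta)=\Big(\int_0^\tau t\,\psi_t\,\dee t\Big)\big(\Id+O(\tau^{1/2})\big).
\]
So for small $\tau$ and every noise path, $y(w',\cdot)$ is a diffeomorphism of the unit ball onto its image. It converges in $C^1$ to $y(w,\cdot)$ as $w'\to w$.

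Now let $\zeta$ be random, independent of $W$, with a continuous density supported in $\{|\zeta|\le r\}$, $r<1$. Given $W$, the law of $y(w',\zeta)$ converges in total variation to that of $y(w,\zeta)$, by a change of variables and Scheff\'e's lemma. Since $u_\tau$ depends on $W$ alone, the same is true of the laws of the pairs $(u_\tau,y)$. Averaging \eqref{eq:girsanov} over $\zeta$, for $w'$ and for $w$, bounds the left side of \eqref{eq:TVgoal} by $2\ep+2C_\tau r$. Let $r\to0$.
\end{proof}

\subsection{The twisted operators}\label{sec:twisted}

Let $L^\infty_V$ be the space of complex Borel functions of $z$ with finite norm $\sup|\varphi|/V$. For complex $s$ define
\[
\cP_s\varphi(z)=\E_{(z,0)}\big[e^{s\rho_1}\varphi(z_1)\big],\qquad\text{so that}\qquad P_n^0(e^{s\rho}\varphi)=e^{s\rho}\,\cP_s^n\varphi .
\]
Since $|\rho_1-\rho_0|\le\int_0^1\norm{\grad u_t}_{L^\infty}\dee t$, Lemma \ref{lem:moments} shows that $s\mapsto\cP_s$ is an entire family of operators on $L^\infty_V$, bounded on $\{|\re s|\le1\}$. For imaginary $s$, the powers of $\cP_s$ are bounded.

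The Krylov--Bogoliubov procedure gives a stationary measure $\hat\mu$ for $(z_t)$ whose $(u,x)$ marginal is the product of $\mu$ and the uniform measure. By Lemma \ref{lem:feller}, $\hat\mu$ has full support.

\begin{lemma}\label{lem:spectral}
Let $|\re s|\le1$.
\begin{enumerate}[label=(\alph*)]
\item $\cP_s$ maps into continuous functions, and $\cP_s^2$ is compact.
\item $\|\cP_s^2\|\to0$ as $|\im s|\to\infty$, uniformly in $\re s$.
\item If $\cP_{iy}\varphi=\omega\varphi$ with $y\in\R$, $|\omega|=1$ and $\varphi\ne0$, then $y=0$, $\omega=1$ and $\varphi$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $\mathcal C=\{z:\norm{u}_{\Hbf'}\le R\}$ is compact. By H\"older's inequality and \eqref{eq:V2},
\[
\frac1{V(u)}\E_{(z,0)}\big[e^{|\rho_1|}V(u_1)\mathbf 1_{z_1\notin\mathcal C}\big]\lesssim\Big(\frac{\PP_u(\norm{u_1}_{\Hbf'}>R)}{V(u)}\Big)^{\ep_0/(1+\ep_0)} .
\]
The right side is small where $V$ is large. By \eqref{eq:smoothing}, it tends to zero on each sublevel set of $V$ as $R\to\infty$. Hence $\|\cP_s\mathbf 1_{\mathcal C^c}\|\to0$ uniformly in $s$. For the claims on $\cP_s^2$, it is therefore enough to prove the corresponding claims on $\mathbf 1_{\mathcal C}\cP_s$.

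By Lemma \ref{lem:feller} and the uniform integrability given by \eqref{eq:V2}, the family $\{P_1^0\Phi:|\Phi|\le e^{|\rho|}V\}$ is equicontinuous. The Arzel\`a--Ascoli theorem gives (a). For (b), take $\Phi=e^{s\rho}\varphi$ with $|\varphi|\le V$, and put $l=\pi/|\im s|$. Then $e^{sl}$ is a negative number, so
\[
|\cP_s\varphi(z)|\le|(1-e^{sl})\cP_s\varphi(z)|=|P_1^0\Phi(z,0)-P_1^0\Phi(z,l)| .
\]
By equicontinuity, this tends to zero with $l$, uniformly in $z\in\mathcal C$, $\varphi$ and $\re s$.

In (c), the continuous functions $|\varphi|\le\cP_0|\varphi|$ have the same integral against $\hat\mu$, so they are equal. Thus, for a fixed $z$, the variable $e^{iy\rho_1}\varphi(z_1)$ lies almost surely in one closed ray from the origin. By Lemma \ref{lem:feller}, $e^{iy\rho}\varphi(z')$ lies in that ray for all $(z',\rho)$. So $y=0$, $\varphi$ is a multiple of a nonnegative function, and $\omega=1$. The same argument applies to $\varphi-\int\varphi\,\dee\hat\mu$, which has mean zero and must therefore vanish.
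\end{proof}

By Riesz--Schauder theory, $\cP_{iy}$ has spectral radius less than $1$ for $y\ne0$. Since the powers of $\cP_0$ are bounded, its eigenvalue $1$ is algebraically simple, with spectral projection $\varphi\mapsto\int\varphi\,\dee\hat\mu$. The rest of its spectrum lies in a smaller disc. By analytic perturbation theory, $\cP_s$ has a simple dominant eigenvalue
\begin{equation}\label{eq:eigen}
\fe(s)=1+\lambda s+O(s^2),\qquad\lambda:=\E_{\hat\mu}(\rho_1-\rho_0),
\end{equation}
for small $s$. This eigenvalue is real when $s$ is real.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:stationary}}]
Uniqueness follows from the convergence $\cP_0^n\varphi\to\int\varphi\,\dee\hat\mu$. By the ergodic theorem, the function $z\mapsto\PP_{(z,0)}(\rho_n/n\to\lambda)$ equals $1$ at $\hat\mu$-almost every point. It is fixed by $\cP_0$, so it equals $1$ everywhere. Since $\xi_n=D\phi^n(x)^{-\top}\xi_0$, letting $\xi_0$ run through a basis shows that
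\[
\lambda=\lim_{n\to\infty}n^{-1}\log|D\phi^n(x)^{-1}| .
\]
A matrix $M$ of determinant one satisfies $|M|\le|M^{-1}|^{d-1}$, with equality if $d=2$. By Theorem \ref{thm:chaos}, $\lambda\ge\lambda_1/(d-1)>0$, and $\lambda=\lambda_1$ if $d=2$.

By \eqref{eq:eigen} and \eqref{eq:V1}, for all small $q>0$ we now have $0<\fe(-q)<1$ and
\begin{equation}\label{eq:negmoment}
\E_w|\xi_t|^{-q}\lesssim\fe(-q)^t\,V(u)\,|\xi|^{-q}\qquad(t\ge0).
\end{equation}
Split \eqref{eq:I} into the intervals $[-n-1,-n]$, and apply \eqref{eq:negmoment} from time $-n$. This gives
\begin{equation}\label{eq:Imoment}
\E I^{q/2}\lesssim\sum_{n\ge0}\fe(-q)^n\,\E\Big[e^{q\int_0^1\norm{\grad u_t}_{L^\infty}\dee t}V(u_1)\Big]<\infty ,
\end{equation}
so $I$ is almost surely finite.
\end{proof}

The operator $\Id-\cP_s$ is invertible in a punctured disc around $0$, by \eqref{eq:eigen}. It is also invertible near each other point of the imaginary axis, and its inverse is bounded for $|\re s|\le1$ and large $|\im s|$. We can therefore fix $q_0\in(0,\frac12]$ with the following properties. Estimate \eqref{eq:negmoment} holds, and $\|\cP_{-q}^n\|$ decays geometrically, for $0<q\le2q_0$. On the strip $|\re s|\le2q_0$, the resolvent $(\Id-\cP_s)^{-1}$ is holomorphic apart from a simple pole at $0$, and it is bounded away from that pole. Its residue is $\varphi\mapsto-\lambda^{-1}\int\varphi\,\dee\hat\mu$.

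\subsection{The renewal theorem}

Define a measure $M_K$ on $\Hbf\times\cM$ by
\begin{equation}\label{eq:MK}
M_K(\Phi)=\frac1\lambda\int_0^\infty\E\big[\Phi(u_0,x_0,r\theta_0)\,e^{-2K^2r^2I}\big]\frac{\dee r}r ,
\end{equation}
and let $\fm_K$ be its $\xi$ marginal. Thus $M_0=\lambda^{-1}\hat\mu\otimes\dee\rho$. Normalize the stationary process by $|\xi_0|=1$. For $\Phi\ge0$, the Markov property, the substitution $r\mapsto r/|\xi_t|$ and stationarity give
\begin{equation}\label{eq:invariance}
M_K(P_t^K\Phi)=M_K(\Phi).
\end{equation}
The same computation shows that $M_0(P_t^K\Phi)$ is given by \eqref{eq:MK} with $I$ replaced by $\int_{-t}^0|\xi_s|^2\,\dee s$. Hence
\begin{equation}\label{eq:decrease}
M_0(P_t^K\Phi)\downarrow M_K(\Phi)\quad\text{as }t\to\infty,\qquad\text{if }M_0(\Phi)<\infty .
\end{equation}

By a \emph{test function} we mean a smooth function $a(\xi)\ge0$ supported in $\{\frac14\le|\xi|\le4\}$. For such $a$ put
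\[
G_T=\int_0^TP_t^Ka\,\dee t,\qquad G=G_\infty .
\]

\begin{proposition}\label{prop:renewal}
There is $\delta_0>0$ such that, for all $K,T\ge0$ and all test functions $a$,
\begin{align}
|G-G_T|(u,x,\xi)&\lesssim\norm{a}_{C^2}\,e^{-\delta_0T}\,V(u)\,|\xi|^{-2q_0},\label{eq:tail}\\
|G(u,x,\xi)-\fm_K(a)|&\lesssim(1+K^2)\norm{a}_{C^2}\,V(u)\,|\xi|^{q_0}.\label{eq:renewal}
\end{align}
\end{proposition}

\begin{proof}
Assume that $\norm{a}_{C^2}=1$, and let $j\in\{0,1,2\}$. Given $z$ and the noise, $\xi_t$ is $e^\rho$ times a fixed vector. The damping factor has the form $\exp(-Je^{2\rho})$ with $J\ge0$, and
\begin{equation}\label{eq:damping}
\big|\partial_\rho^j\big(1-\exp(-Je^{2\rho})\big)\big|\lesssim\min\{1,Je^{2\rho}\}.
\end{equation}
By \eqref{eq:negmoment},
\[
|\partial_\rho^jP_t^Ka|\lesssim\PP_w(\tfrac14\le|\xi_t|\le4)\lesssim e^{-\delta_0t}Ve^{-2q_0\rho}.
\]
This proves \eqref{eq:tail} and the bound $|\partial_\rho^jG|\lesssim Ve^{-2q_0\rho}$. Using $\PP_w(|\xi_t|\ge\frac14)\le4\E_w|\xi_t|$ instead, we get $|\partial^j_\rho G_1|\lesssim Ve^\rho$.

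Since $G=G_1+P_1^KG$, we have
\[
R:=G-P_1^0G=G_1-(P_1^0-P_1^K)G .
\]
The first expression gives $|\partial_\rho^jR|\lesssim Ve^{-2q_0\rho}$. By \eqref{eq:damping} and \eqref{eq:V1}, the second gives $|\partial_\rho^jR|\lesssim V(e^\rho+K^2e^{(2-2q_0)\rho})$. Together they show that $|\partial_\rho^jR|\lesssim(1+K^2)Ve^{-2q_0|\rho|}$. So the function
\[
\tilde R(s)=\int_\R e^{-s\rho}R(\cdot,\rho)\,\dee\rho\in L^\infty_V
\]
is holomorphic for $|\re s|<2q_0$, and $\|\tilde R(s)\|\lesssim(1+K^2)(1+|s|)^{-2}$ for $|\re s|\le q_0$.

As $\|\cP_{-2q_0}^n\|\to0$, we have $P_n^0G\to0$, and so $G=\sum_{n\ge0}P_n^0R$. On the line $\re s=-q_0$, the norms $\|\cP_s^n\|\le\|\cP_{-q_0}^n\|$ are summable. Fourier inversion gives
\[
G(\cdot,\rho)=\frac1{2\pi i}\int_{\re s=-q_0}e^{s\rho}(\Id-\cP_s)^{-1}\tilde R(s)\,\dee s .
\]
Move the contour to $\re s=q_0$. The new integral is $O((1+K^2)Ve^{q_0\rho})$, and the pole contributes $\lambda^{-1}\int\tilde R(0)\,\dee\hat\mu=M_0(R)$.

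It remains to compute $M_0(R)$. We have $G=\sum_nP_n^KG_1$, and $P_1^0-P_1^K$ preserves positivity. By monotone convergence, the $P^0_1$-invariance of $M_0$, and \eqref{eq:decrease},
\[
M_0(R)=M_0(G_1)-\sum_{n\ge0}\big(M_0(P_n^KG_1)-M_0(P_{n+1}^KG_1)\big)=\lim_{n\to\infty}M_0(P_n^KG_1)=\fm_K(a).\qedhere
\]
\end{proof}

The lower bound in Batchelor's law will come from the following lemma.

\begin{lemma}\label{lem:positive}
For each $K\ge0$ and $\xi_*\ne0$ there is $c>0$ such that $\fm_K(E)\ge c|E|$ for all Borel subsets $E$ of some ball around $\xi_*$.
\end{lemma}

\begin{proof}
Choose smooth fields $h_1,\dots,h_d$ such that the vectors $-Dh_j(0)^\top\xi_*$ form the standard basis, and split $Z$ as in Lemma \ref{lem:split}. Apply Lemma \ref{lem:fixed} in $C([0,\tau];\Hbf)$. It shows that $\xi_\tau$ is a $C^1$ function of $(w,\bar Z,\zeta)$ near the point $w=(0,0,\xi_*)$, $\bar Z=0$, $\zeta=0$. At this point $\xi_\tau=\xi_*$ and $\partial_\zeta\xi_\tau=\frac\tau2(\Id+O(\tau))$. Fix $\tau$ so that this matrix is invertible.

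By the implicit function theorem, there are neighborhoods $O$ of $(0,0,\xi_*)$ and $O'$ of $0$, and a ball around $\xi_*$, with the following property. For $w\in O$ and $\bar Z\in O'$, the map $\zeta\mapsto\xi_\tau$ sends an open subset of $\{|\zeta|\le1\}$ diffeomorphically onto that ball. On this subset, uniformly in $(w,\bar Z)$, its Jacobian is bounded above, and the damping factor and the density of $\zeta$ are bounded below. Also $\PP(\bar Z\in O')>0$, since $\bar Z$ is a centered Gaussian. Hence $P_\tau^K\mathbf 1_{\{\xi\in E\}}\ge c'|E|$ on $O$.

By \eqref{eq:invariance}, $\fm_K(E)\ge c'M_K(O)|E|$. Finally $M_K(O)>0$, because $\hat\mu$ has full support and $I<\infty$.
\end{proof}

\section{The coarse-grained spectrum}\label{sec:coarse}

In this section $N\ge2$ is a real number, $\kappa\in[0,\kappa_0]$ and $K=\sqrt\kappa N$. Put $m_0=d+3$, $m_1=2m_0+4$ and $m_2=2m_1+4$. Our goal is the following.

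\begin{proposition}\label{prop:coarse}
There are $C,\delta_1>0$ such that, for every test function $a$,
\[
\Big|\sum_ka(k/N)\Gamma_\kappa(k)-\chi\,\fm_K(a)\Big|\lesssim(1+K)^C\norm{a}_{C^{m_2}}N^{-\delta_1}.
\]
\end{proposition}

\subsection{Symbols and quadratic forms}

For real symbols $a(x,\xi)$ on $\T^d\times\R^d$ and real $f\in L^2(\T^d)$, define
\[
\norm{a}_{(m)}=\sum_{|i|\le2,\ |j|\le m}\sup\brak{\xi}^m|\partial_x^i\partial_\xi^ja|,\qquad\check a(x,y)=(2\pi)^{-d}\int_{\R^d}a(x,\xi)e^{i\xi\cdot y}\,\dee\xi,
\]
\[
\cQ(a,f)=\re\int_{\T^d}\int_{\R^d}\check a(x,y)f(x)f(x-y/N)\,\dee y\,\dee x .
\]
If $a$ does not depend on $x$, then $\cQ(a,f)=\sum_ka(k/N)|\hat f(k)|^2$. Integration by parts gives
\begin{equation}\label{eq:check}
|\partial_x^i\partial_y^j\check a(x,y)|\lesssim\norm{a}_{(m_0)}\brak{y}^{-d-3}\qquad(|i|,|j|\le2).
\end{equation}
We repeatedly use that $\int|f(x)f(x-y/N)|\,\dee x\le\norm{f}_{L^2}^2$.

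\begin{lemma}\label{lem:forms}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $\cQ(a,f)\le\big(\sup a+CN^{-1/2}\norm{a}_{(m_0)}\big)\norm{f}_{L^2}^2$.
\item $|\cQ(a,f)|\lesssim N\norm{a}_{(m_0)}\norm{f}_{H^{-1}}\norm{f}_{L^2}$.
\item $|\cQ(a,b)-\int a(x,0)b(x)^2\,\dee x|\lesssim N^{-1}\norm{a}_{(m_0)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a real $\varphi\in C_c^\infty(\R^d)$ with $\int\varphi^2=1$. Put $\varphi_N=N^{d/4}\varphi(N^{1/2}\,\cdot)$ and $f_{x'}=\varphi_N(\cdot-x')f\in L^2(\R^d)$. By Plancherel's theorem on $\R^d$,
\[
\int_{[0,2\pi]^d}\int_{\R^d}a(x',\xi/N)\,|\widehat{f_{x'}}(\xi)|^2\,\dee\xi\,\dee x'\le(\sup a)\norm{f}_{L^2}^2 .
\]
The left side is obtained from $\cQ(a,f)$ by replacing $\check a(x,y)$ with
\[
\int_{\R^d}\check a(x-v,y)\,\varphi_N(v)\,\varphi_N(v-y/N)\,\dee v .
\]
By \eqref{eq:check}, the two kernels differ by $O(N^{-1/2}\norm{a}_{(m_0)}\brak{y}^{-d-2})$. This proves (a).

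For (b), the function $x\mapsto\int\check a(x,y)f(x-y/N)\,\dee y$ has gradient $\int[(\grad_x+N\grad_y)\check a](x,y)f(x-y/N)\,\dee y$. So its $H^1$ norm is $O(N\norm{a}_{(m_0)}\norm{f}_{L^2})$. For (c), use $\int\check a(x,y)\,\dee y=a(x,0)$ and $\norm{b-b(\cdot-y/N)}_{L^2}\lesssim|y|/N$.
\end{proof}

For a symbol $a(u,x,\xi)$ that also depends on the velocity, put $\cQ_t(a)=\E\,\cQ(a(u_t,\cdot),f_t)$. The next lemma is a form of Egorov's theorem with diffusion.

\begin{lemma}\label{lem:egorov}
Let $t,T\ge0$.
\begin{enumerate}[label=(\alph*)]
\item If $\norm{a(u,\cdot)}_{(2m+4)}\le\bar V(u)$, then $\|P_T^Ka(u,\cdot)\|_{(m)}\lesssim_m(1+K)^Ce^{CT}\bar V(u)$.
\item If $\norm{a(u,\cdot)}_{(m_1)}\le\bar V(u)$, then $|\cQ_{t+T}(a)-\cQ_t(P_T^Ka)|\lesssim(1+K)^Ce^{CT}N^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a velocity path on $[0,T]$. For $0\le s\le T$, let $(x_r,\xi_r)$ solve \eqref{eq:cotangent} with value $(x,\xi)$ at time $s$, and put
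\[
a_s(x,\xi)=a(u_T,x_T,\xi_T)\exp\Big(-2K^2\int_s^T|\xi_r|^2\,\dee r\Big).
\]
Then $P_T^Ka=\E_ua_0$. We have $x_r=\phi(x)$ and $\xi_r=M(x)\xi$, where by Gr\"onwall's inequality
\[
\norm{D\phi}_{C^1}+\norm{M}_{C^2}+\|M^{-1}\|_{C^0}\lesssim\cD_T^C .
\]
Up to powers of $(1+K)\cD_T$, each $\xi$ derivative of $a_s$ costs at most a factor $\brak{\xi}$, and each $x$ derivative at most a factor $\brak{\xi}^2$. At most $m+2$ derivatives fall on $a$, and at most two of them are in $x$. Hence
\begin{equation}\label{eq:symbolgrowth}
\norm{a_s}_{(m)}\lesssim_m\big((1+K)\cD_T\big)^C\norm{a(u_T,\cdot)}_{(2m+4)} ,
\end{equation}
and (a) follows from \eqref{eq:V1}.

For (b), note that $\partial_sa_s+u_s\cdot\grad_xa_s-(Du_s^\top\xi)\cdot\grad_\xi a_s-2K^2|\xi|^2a_s=0$. Since $Du_s$ is traceless, this is equivalent to
\begin{equation}\label{eq:backward}
\partial_s\check a_s+u_s(x)\cdot\grad_x\check a_s+(Du_s(x)y)\cdot\grad_y\check a_s+2K^2\Delta_y\check a_s=0 .
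\end{equation}
If $f_s$ solves the advection-diffusion equation, then $\Phi_s(x,y)=f_s(x)f_s(x-y/N)$ solves
\[
\partial_s\Phi+u_s(x)\cdot\grad_x\Phi+N\big(u_s(x)-u_s(x-y/N)\big)\cdot\grad_y\Phi=\big(\kappa\Delta_x+2\kappa N\,\grad_x\cdot\grad_y+2K^2\Delta_y\big)\Phi .
\]
The drift here is divergence free in $(x,y)$. Integrating by parts and using \eqref{eq:backward}, we obtain
\[
\frac{\dee}{\dee s}\cQ(a_s,f_s)=\re\iint\Phi_s\Big(\big[N(u_s(x)-u_s(x-y/N))-Du_s(x)y\big]\cdot\grad_y+\kappa\Delta_x+2\kappa N\,\grad_x\cdot\grad_y\Big)\check a_s .
\]
The square bracket is $O(N^{-1}|y|^2\norm{u_s}_{C^2})$, and $\kappa\le\kappa N=K^2/N$. By \eqref{eq:check},
\[
\Big|\frac{\dee}{\dee s}\cQ(a_s,f_s)\Big|\lesssim N^{-1}\big(\norm{u_s}_{C^2}+K^2\big)\norm{a_s}_{(m_0)}\norm{f_s}_{L^2}^2 .
\]
Apply this on the interval $[t,t+T]$ and take expectations. Part (b) follows from \eqref{eq:symbolgrowth}, \eqref{eq:V1}, stationarity and the Markov property.
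\end{proof}

\subsection{The flux through a window of frequencies}

Fix a smooth function $\psi:\R^d\to[0,1]$ that equals $1$ on $\{|\xi|\le1\}$ and vanishes on $\{|\xi|\ge2\}$.

\begin{proof}[\textbf{Proof of Proposition \ref{prop:coarse}}]
Write $\mathcal A=(1+K)^C\norm{a}_{C^{m_2}}$, where $C$ may increase from line to line. By \eqref{eq:MK}, $\fm_K(a)\lesssim\mathcal A$. Given $T>0$, define $r\in(0,1)$ by $r^{2q_0}=e^{-\delta_0T/2}$, and put
\[
\Psi=\psi(\xi/r)\,\fm_K(a)+\big(1-\psi(\xi/r)\big)\,G_T .
\]
Use \eqref{eq:renewal} for $|\xi|\le2r$ and \eqref{eq:tail} for $|\xi|\ge r$. They give
\[
|\Psi-G|\lesssim\mathcal Ae^{-\delta_0T/4}V\qquad(\xi\ne0).
\]
Since $G-P_1^KG=G_1$, the symbol $\mathcal R=\Psi-P_1^K\Psi-G_1$ equals $(\Id-P_1^K)(\Psi-G)$. So it satisfies $|\mathcal R|\lesssim\mathcal Ae^{-\delta_0T/4}V$, also at $\xi=0$ by continuity. By Lemma \ref{lem:egorov}(a),
\[
\norm{\Psi(u,\cdot)}_{(m_1)}+\norm{\mathcal R(u,\cdot)}_{(m_0)}\lesssim\mathcal Ae^{CT}\bar V(u).
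\]
Apply Lemma \ref{lem:egorov}(b) to $\Psi$ and to $a$, and Lemma \ref{lem:forms}(a) to $\pm\mathcal R$. For each integer $j\ge0$ we get
\[
\Big|\cQ_j(\Psi)-\cQ_{j+1}(\Psi)-\int_j^{j+1}\cQ_t(a)\,\dee t\Big|\lesssim\mathcal A\big(e^{-\delta_0T/4}+e^{CT}N^{-1/2}\big).
\]
Choose $T=c\log N$ with $c$ so small that $e^{CT}\le N^{1/4}$. The right side is then $O(\mathcal AN^{-2\delta_1})$ for some $\delta_1\in(0,\frac18]$.

Sum over $0\le j<J=\lceil C'\log N\rceil$. Since $\Psi=\fm_K(a)$ at $\xi=0$, Lemma \ref{lem:forms}(c) gives $\cQ_0(\Psi)=\chi\fm_K(a)+O(\mathcal AN^{-3/4})$. By Lemma \ref{lem:forms}(b) and Theorem \ref{thm:mixing}, both $\cQ_J(\Psi)$ and $\int_J^\infty\cQ_t(a)\,\dee t$ are $O(\mathcal AN^{-1})$ if $C'$ is large. Therefore
\[
\int_0^\infty\cQ_t(a)\,\dee t=\chi\,\fm_K(a)+O(\mathcal AN^{-2\delta_1}\log N).
\]
By \eqref{eq:Gamma}, the left side is $\sum_ka(k/N)\Gamma_\kappa(k)$.
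\end{proof}

\section{Proof of Batchelor's law}\label{sec:proof}

\subsection{The pointwise asymptotics}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $\varphi_\ep\ge0$ be an even standard mollifier supported in $\{|\xi|\le\ep\}$. For $\ep\le\frac1{16}$ and $\frac12\le|\xi|\le2$, put
\[
m_K^\ep(\xi)=\fm_K*\varphi_\ep(\xi),\qquad\omega=\frac{\ep}{1+K}.
\]
Suppose that $\kappa\le\kappa_0$, $K=\sqrt\kappa N$, $\ep N\ge1$ and $|k/N-\xi|\le\ep$. Apply Proposition \ref{prop:coarse} to $a=\varphi_\ep(\cdot-\xi)$. We have $\sum_{k'}a(k'/N)=N^d(1+O((\ep N)^{-1}))$, and Proposition \ref{prop:holder} compares each $\Gamma_\kappa(k')$ in the sum with $\Gamma_\kappa(k)$. For some $C_1\ge1$, this gives
\begin{equation}\label{eq:master}
\big|N^d\,\Gamma_\kappa(k)-\chi\,m_K^\ep(\xi)\big|\lesssim\omega^\gamma\log N+\omega^{-C_1}N^{-\delta_1}.
\end{equation}

\emph{Step 1: the measure $\fm_K$ has a density.} Given $K$ and $\ep$, choose $N=\omega^{-C_2}$ and $\kappa=K^2/N^2$. If $C_2$ is large, then $\kappa\le\kappa_0$, the right side of \eqref{eq:master} is $O(\omega^{\gamma/2})$, and there is $k$ with $|k/N-\xi|\le\ep/4$. Using \eqref{eq:master} twice with this $k$, we get
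\[
|m_K^\ep(\xi)-m_K^{\ep'}(\xi')|\lesssim\omega^{\gamma/2}\qquad\text{for }\ep/2\le\ep'\le\ep,\quad|\xi-\xi'|\le\ep/4 .
\]
Also $m_K^{1/16}\lesssim(1+K)^{-\gamma/2}$, by \eqref{eq:master} and the first bound of Proposition \ref{prop:holder}. Summing over dyadic values of $\ep$, we see that $m_K^\ep$ converges uniformly on $\{\frac12\le|\xi|\le2\}$. Its limit $m_K$ is the density of $\fm_K$ in this annulus, and there
\begin{equation}\label{eq:density}
|m_K-m_K^\ep|\lesssim\omega^{\gamma/2},\qquad\norm{m_K}_{C^{\gamma/2}}\lesssim(1+K)^{-\gamma/2}.
\end{equation}

\emph{Step 2: the profile.} Define $F(K,\theta)=m_K(\theta)$. By \eqref{eq:MK}, $\fm_K(rE)=\fm_{rK}(E)$ for $r>0$. So $\fm_K$ has the continuous density $|\xi|^{-d}F(K|\xi|,\xi/|\xi|)$ on $\R^d\setminus\{0\}$. Comparing with \eqref{eq:MK} in polar coordinates gives \eqref{eq:F}.

By \eqref{eq:F} and \eqref{eq:density}, $F$ is weakly continuous in $K$ and equicontinuous in $\theta$, hence jointly continuous. It is strictly positive by Lemma \ref{lem:positive}. By \eqref{eq:F} and \eqref{eq:Imoment}, the function $F(0,\cdot)-F(K,\cdot)$ is nonnegative and has integral
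\[
\lambda^{-1}\E(1-e^{-2K^2I})\lesssim K^q
\]
for some $q>0$. Interpolating with its uniform H\"older bound completes the proof of \eqref{eq:Fbounds}.

\emph{Step 3: conclusion.} Let $\kappa$ and $k$ be given, and put $N=|k|$, $K=\sqrt\kappa N$ and $c=\delta_1/(4C_1)$. By Proposition \ref{prop:holder} and \eqref{eq:density}, we may assume that $N$ is large. If $1+K\ge N^c$, the same bounds show that both terms in \eqref{eq:main} are $O(N^{-c\gamma/2})$. If $1+K<N^c$, take $\ep=N^{-c}$ and $\xi=k/|k|$. Then $N^{-2c}\le\omega\le N^{-c}$, and \eqref{eq:main} follows from \eqref{eq:master} and \eqref{eq:density}.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:twosided}}]
The function $F$ is bounded above and below on $[0,L]\times\Sp^{d-1}$. So Theorem \ref{thm:main} gives the upper bound for all $k$, and the lower bound outside a finite set of $k$ that depends on $L$. Since $\Gamma_\kappa(k)\to\Gamma_0(k)$ as $\kappa\to0$, it remains to show that $\Gamma_0(k)>0$ for each $k\ne0$.

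Suppose that $\Gamma_0(k)=0$. By \eqref{eq:Gamma} and continuity in time, $\int b\,e^{ik\cdot\phi^1}\dee x=0$ almost surely. By Lemma \ref{lem:support} and approximation of the velocity in $L^1_tC^1_x$, the same holds when $\phi^1$ is replaced by a composition of the flows of two smooth fields $v,v'$, run for arbitrary times. Differentiating in these times, we find that $b$ is orthogonal to
\[
v\cdot\grad e^{ik\cdot x}\qquad\text{and}\qquad v'\cdot\grad(v\cdot\grad e^{ik\cdot x}).
\]
By linearity, $v$ and $v'$ may be complex. If $k'$ is not parallel to $k$, choose $v=v_0e^{i(k'-k)\cdot x}$ with $v_0\perp k'-k$ and $v_0\cdot k\ne0$. Then $v\cdot\grad e^{ik\cdot x}$ is a nonzero multiple of $e^{ik'\cdot x}$. Every nonzero wavevector is reached in at most two such steps. Thus $b=0$, a contradiction.
\end{proof}

\subsection{Shells, balls and higher moments}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:shells}}]
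Let $m_*(\xi)=|\xi|^{-d}F(0,\xi/|\xi|)$. By Theorem \ref{thm:main}, for $\xi$ in the unit cube centered at $k$,
\[
\Gamma_\kappa(k)=\chi\,m_*(\xi)+O\big(|k|^{-d}(|k|^{-\delta}+(\sqrt\kappa|k|)^\delta)\big).
\]
By \eqref{eq:F}, the integral of $m_*$ over $\{N\le|\xi|<N'\}$ is $\lambda^{-1}\log(N'/N)$. The cubes that meet a sphere of radius $N$ contribute $O(1/N)$. This proves (a), and (b) for $N\le\kappa^{-1/2}$. The modes with $|k|>\kappa^{-1/2}$ contribute $O(1)$, because $2\kappa\E\norm{\grad g^\kappa}_{L^2}^2=\chi$. This completes (b).

By the same identity, the modes with $\sqrt\kappa|k|>L$ contribute at most $\chi L^{2s-2}$ to $\kappa^s\E\norm{g^\kappa}_{H^s}^2$. By \eqref{eq:main}, the other modes give a Riemann sum up to an error $o(1)$. By \eqref{eq:F}, it converges to $\frac\chi\lambda\int_0^LK^{2s-1}\E e^{-2K^2I}\dee K$. Letting $L\to\infty$ proves (c), including the finiteness of the limit.
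\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:LLN}}]
Put $t_N=\lambda^{-1}\log N$. All limits below are uniform in $\kappa\le N^{-2}$. We first claim that
\begin{equation}\label{eq:late}
\int_{t_N}^\infty\E\norm{\Pi_{\le N}f_t}_{L^2}^2\,\dee t=o(t_N).
\end{equation}
Fix a small $\ep>0$, and let $e(t,N')=\sum_k\psi(k/N')\E|\hat f_t(k)|^2$. By \eqref{eq:eigen}, there is a small $q>0$ with $\fe(-q)\le e^{-q(\lambda-\ep/2)}$. Then \eqref{eq:negmoment} gives
\[
P_T^K\psi(u,x,\xi)-\psi(e^{(\lambda-\ep)T}\xi)\le Ce^{-q\ep T/2}V(u).
\]
Use Lemmas \ref{lem:egorov} and \ref{lem:forms}(a) at a scale $N'\in[N^\ep,N]$, so that $K=\sqrt\kappa N'\le1$. They yield
\[
e(t+T,N')\le e(t,e^{-(\lambda-\ep)T}N')+Ce^{-q\ep T/2}+Ce^{CT}N^{-\ep/2}.
\]
Take $T=\ep'\log N$ with $\ep'$ small compared with $\ep$, so that both errors are $o(1)$. Starting from $N'=N$, a bounded number of iterations brings the scale below $N^\ep$, in total time at most $(\lambda-\ep)^{-1}\log N$. For $N'\le N^\ep$, Theorem \ref{thm:mixing} gives $e(t,N')=o(1)$ once $t\ge C\ep\log N$. Hence $\E\norm{\Pi_{\le N}f_t}_{L^2}^2=o(1)$, uniformly in $t\ge(1+C\ep)t_N$. By Theorem \ref{thm:mixing} again, the times $t\ge C\log N$ contribute $O(1)$ to \eqref{eq:late}. Since $\ep$ is arbitrary, \eqref{eq:late} follows.

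By \eqref{eq:late} and Corollary \ref{cor:shells}(b),
\begin{equation}\label{eq:early}
\int_0^{t_N}\E\Big[\big(\chi-\norm{f_t}_{L^2}^2\big)+\norm{(\Id-\Pi_{\le N})f_t}_{L^2}^2\Big]\,\dee t=o(t_N),
\end{equation}
and both terms in the integrand are nonnegative. Let $\tilde g_t=\int_{-t_N}^tS^\kappa_{t,s}b\,\dee\beta_s$. By It\^o's isometry, \eqref{eq:late} and \eqref{eq:early},
\[
\E\norm{\Pi_{\le N}g^\kappa-\tilde g_0}_{L^2}^2=o(t_N),\qquad\E\norm{\tilde g_0}_{L^2}^2=\chi t_N-o(t_N).
\]
It\^o's formula gives
\[
\norm{\tilde g_0}_{L^2}^2=\chi t_N-2\kappa\int_{-t_N}^0\norm{\grad\tilde g_t}_{L^2}^2\,\dee t+2\int_{-t_N}^0\brak{\tilde g_t,b}\,\dee\beta_t .
\]
The dissipation term has a fixed sign, and its expectation is $o(t_N)$. The martingale has variance $O(t_N)$, because $\E\norm{\tilde g_t}_{H^{-1}}^2\lesssim1$. Hence $\norm{\Pi_{\le N}g^\kappa}_{L^2}^2/t_N\to\chi$ in $L^1(\Omega)$. The upper bounds in \eqref{eq:cumulative} give convergence in every $L^p(\Omega)$.
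\end{proof}

\section{Anisotropy at small scales}\label{sec:aniso}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:aniso}}]
By \eqref{eq:F}, $\lambda F(0,\theta)\,\dee\theta$ is the law of $\theta_0=(\theta_0^1,\theta_0^2)$. We must show that $\theta_0^1\to0$ in probability as $\ep\to0$. Constants in this proof do not depend on $\ep$.

We first show that the velocity is close to a shear flow. Let $e_*=c_*(\sin x^2,0)$ be the distinguished mode and $W^*$ its Brownian motion. Write $u=u^<+u^>$, where $u^<$ contains the modes with $|k|=1$. The stationary energy and enstrophy balances \cite{KS} are
\[
2\nu\E\norm{\grad u}_{L^2}^2=\sum q_m^2,\qquad2\nu\E\norm{\Delta u}_{L^2}^2=\sum|k|^2q_m^2 .
\]
Subtracting them gives $\E\norm{u^>}_{H^1}^2\lesssim\ep^2$. Since $B(u^<,u^<)=0$, the four modes with $|k|=1$ satisfy
\[
\E|\brak{B(u,u),e_m}|\lesssim\E\big[\norm{u}_{L^2}\norm{u^>}_{L^2}\big]\lesssim\ep .
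\]
Let $\dee y_t=-\nu y_t\,\dee t+\dee W_t^*$ with $y_0=\brak{u_0,e_*}$. Duhamel's formula gives $\E|\brak{u_t,e_*}-y_t|\lesssim\ep$. Together with stationarity, it also gives $\E|\brak{u_t,e_m}|\lesssim\ep$ for the other three modes. Thus $v_t=u_t-y_te_*$ satisfies $\E\norm{v_t}_{H^1}\lesssim\ep$ for $t\ge0$.

Start the process from $\hat\mu$, with $\xi_0=\theta_0$. Given $(u_0,W)$, the point $x_t$ is uniformly distributed, by incompressibility. So $\E(|v_t(x_t)|+|Dv_t(x_t)|)\lesssim\ep$. Fix $T\ge1$. Since $\E\int_0^T|y_t|\,\dee t\lesssim T$, Gr\"onwall's inequality for \eqref{eq:cotangent} shows that $\theta_T-\bar\xi/|\bar\xi|\to0$ in probability as $\ep\to0$, where
\[
\bar\xi=\Big(\theta_0^1,\ \theta_0^2-c_*\theta_0^1\cos(x_0^2)\int_0^Ty_t\,\dee t\Big).
\]
Let $r>0$. Given $z_0$, the event $|\bar\xi^1|\ge r|\bar\xi|$ confines $\int_0^Ty_t\,\dee t$ to an interval of length $O(1/(r|\cos x_0^2|))$. This integral is conditionally Gaussian with variance $\gtrsim T$. Since $\theta_T$ and $\theta_0$ have the same law,
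\[
\limsup_{\ep\to0}\PP(|\theta_0^1|\ge2r)\lesssim\int_0^{2\pi}\min\Big\{1,\frac1{r\sqrt T\,|\cos s|}\Big\}\,\dee s .
\]
The right side tends to zero as $T\to\infty$.
\end{proof}

\end{document}
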